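\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\col}{col}
\newcommand{\K}{\mathbb K}
\newcommand{\cc}{\mathfrak c}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\mathcal S}
\newcommand{\va}{\varphi}
\newcommand{\one}{\mathbf 1}

\title{\sc An almost full embedding of the category of graphs into the category of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in ZFC, embeddings $G$ of the category of graphs into the category of Banach spaces for which the natural maps
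$$
\ell_1(\Hom(X,Y))\longrightarrow \LL(GX,GY)/\Sing(GX,GY)
$$
are isometric isomorphisms. Here $\Sing$ is the ideal of strictly singular operators. The values of $G$ can be made to contain any given Banach space with no copy of $\ell_\infty$. It follows that a Banach space is a subspace of an indecomposable Banach space if and only if it does not contain $\ell_\infty$. In particular there are indecomposable Banach spaces of arbitrarily large density, a statement which Koszmider, Shelah and \'Swi\c{e}tek obtained from the generalized continuum hypothesis.
\end{abstract}

\section{Introduction}

Let $Z$ be a real or complex Banach space which contains no isomorphic copy of $\ell_\infty$. We construct a functor $G$ from graphs to Banach spaces, whose values contain $Z$ isometrically, such that the maps
\begin{equation}\label{eq-main}
\ell_1(\Hom(X,Y))\longrightarrow \LL(GX,GY)/\Sing(GX,GY)
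\end{equation}
are isometric isomorphisms. Here $\LL$ denotes bounded operators, and $\Sing$ denotes the strictly singular ones, those which are not bounded below on any infinite-dimensional subspace. A graph is a set with a binary relation, and its morphisms are the maps preserving the relation.

A Banach space is \emph{indecomposable} if it is not a direct sum of two infinite-dimensional closed subspaces. By (\ref{eq-main}), $GX$ is indecomposable whenever the only endomorphism of $X$ is the identity. Hence \emph{a Banach space embeds into an indecomposable one if and only if it does not contain $\ell_\infty$} (Corollary~\ref{cor-embed}). We also obtain rigid systems of Banach spaces of arbitrarily large density, a realization of all monoid algebras $\ell_1(N)$ as quotients $\LL/\Sing$, and a characterization of Vop\v{e}nka's principle.

The proof has two parts. Section~\ref{sec-axioms} lists four axioms on a functor, and Section~\ref{sec-proof} derives (\ref{eq-main}) from them (Main Theorem~\ref{main}). Section~\ref{sec-construction} constructs a functor which satisfies the axioms. The idea is to make many attempts to extend the inclusion of each separable subspace to a map on $\ell_\infty$, without requiring the attempts to be linear. The vectors which measure their failure are tied together by a strong colouring. This forces an operator $T$ to act on all such vectors of some attempt as a single element $a$ of $\ell_1(\Hom(X,Y))$. On the given subspace, $T-a$ then factors through $\ell_\infty$. Section~\ref{sec-applications} contains the applications.

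Full embeddings of graphs into other categories are the subject of \cite{PT}. Where the target has unavoidable extra morphisms, one asks for an \emph{almost full} embedding. Prze\'zdziecki \cite{P} found one into abelian groups. G\"obel and Prze\'zdziecki \cite{GP} found them into modules over cotorsion-free rings, by combining realization theorems for endomorphism algebras, such as that of Corner and G\"obel \cite{CG}, with countably directed colimits. For Banach spaces the unavoidable morphisms include absolutely convergent linear combinations and operators of finite rank, which explains the form of (\ref{eq-main}). The absence of $\ell_\infty$ plays the role of cotorsion-freeness.

The first infinite-dimensional indecomposable Banach space is due to Gowers and Maurey \cite{GM1}, who later realized certain algebras of shifts modulo strictly singular operators \cite{GM2}. Hereditarily indecomposable spaces embed into $\ell_\infty$, so they have density at most the continuum. The indecomposable $C(K)$-spaces of Koszmider \cite{K} and Plebanek \cite{Pl} have density continuum. The closest earlier result is that of Koszmider, Shelah and \'Swi\c{e}tek \cite{KSS}: under GCH there are arbitrarily large indecomposable $C(K)$-spaces. We know of no earlier ZFC example of density above the continuum. Our spaces are not of the form $C(K)$, and we do not remove GCH from the statement about such spaces. As for embeddings, Argyros and Raikoftsalis \cite{ArR} showed that every separable reflexive space embeds into an indecomposable one; see also \cite{AFH}.

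Several ideas are borrowed. The passage from countable to arbitrary graphs follows \cite{P,GP}. Controlling operators by a colouring of pairs goes back to Shelah and Stepr\=ans \cite{SS}. The colouring we use rests on a theorem of Rinot \cite{Ri}, which extends work of Shelah \cite{Sh}. Almost disjoint families are used as in Whitley's proof \cite{W} that $c_0$ is not complemented in $\ell_\infty$.

\section{The axioms}\label{sec-axioms}

\emph{Convention.} Throughout the paper:
\begin{itemize}
\item The scalar field $\K$ is $\mathbb R$ or $\mathbb C$. \emph{Rational} refers to $\mathbb Q$ or $\mathbb Q(i)$ respectively.
\item Operators are bounded and linear, and maps act from the left.
\item Countable sets may be finite or empty, subgraphs are induced, and $\cc=2^{\aleph_0}$.
\end{itemize}

An operator is \emph{completely continuous} if it sends weakly null sequences to norm null sequences. We call it \emph{negligible} if it is both weakly compact and completely continuous. By the Eberlein--\v{S}mulian theorem, negligibility can be tested on separable subspaces. A negligible operator is strictly singular. Indeed, a closed subspace on which it is bounded below is reflexive and has the Schur property, so it is finite-dimensional.

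Rosenthal \cite{Ro} proved that every operator from $\ell_\infty$ to a space containing no copy of $\ell_\infty$ is weakly compact. Grothendieck \cite{Gr} proved that weakly compact operators on $C(K)$-spaces are completely continuous. Together these give the following.

\begin{theorem}\label{rosenthal}
Every operator from $\ell_\infty$ to a Banach space containing no copy of $\ell_\infty$ is negligible.
\end{theorem}

Let $G$ be a functor from graphs to Banach spaces and linear contractions. We abbreviate $\ell_1(\Hom(X,Y))$ to $\ell_1(X,Y)$. An element $a$ of this space defines an operator $Ga=\sum_\va a(\va)G\va$ of norm at most $\|a\|$. For a subgraph $C\subseteq X$ we define $a|C\in\ell_1(C,Y)$ by
$$(a|C)(\sigma)=\sum_{\va|C=\sigma}a(\va).$$

\noindent The axioms on the values of $G$:
\begin{itemize}
\item[A1] The inclusion of a subgraph $C\subseteq X$ induces an isometric embedding, written $GC\subseteq GX$. Every countable subset of $GX$ lies in $GC$ for some countable subgraph $C$.
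\item[A2] No $GX$ contains a copy of $\ell_\infty$.
\end{itemize}
The axioms on operators, for every countable graph $C$:
\begin{itemize}
\item[B1] There is a subspace $E_C\subseteq GC$ isometric to $\ell_1$ such that $\|(Ga)y\|=\|a\|\,\|y\|$ for all graphs $Y$, all $a\in\ell_1(C,Y)$ and all $y\in E_C$.
\item[B2] For every graph $Y$, every operator $T:GC\to GY$ and every separable closed subspace $E\subseteq GC$ there is an $a\in\ell_1(C,Y)$ such that the restriction of $T-Ga$ to $E$ factors through $\ell_\infty$.
\end{itemize}

\section{The axiomatic proof of the almost full embedding}\label{sec-proof}

In this section $G$ satisfies the four axioms.

\begin{lemma}\label{lem-norm}
If $a\in\ell_1(X,Y)$ and $W:GX\to GY$ is strictly singular or weakly compact, then $\|Ga+W\|\ge\|a\|$. In particular, $Ga$ is strictly singular or weakly compact only when $a=0$.
\end{lemma}

\begin{proof}
Choose a countable $C\subseteq X$ on which the countably many maps in the support of $a$ are pairwise distinct. Then $\|a|C\|=\|a\|$, and B1 gives $\|(Ga)y\|=\|a\|$ for every unit vector $y\in E_C$. Since $E_C$ is infinite-dimensional and not reflexive, $W$ is not bounded below on it. The inequality follows. For the last assertion take $W=-Ga$.
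\end{proof}

\begin{lemma}\label{lem-countable}
Let $C$ be countable and let $T:GC\to GY$ be an operator. There is a unique $a\in\ell_1(C,Y)$ such that $T-Ga$ is negligible. It satisfies $\|a\|\le\|T\|$.
\end{lemma}

\begin{proof}
Let $E$ be a separable closed subspace containing $E_C$. By B2, A2 and Theorem~\ref{rosenthal}, there is an $a_E$ such that $T-Ga_E$ is negligible on $E$. For two such subspaces, $G(a_E-a_{E'})$ is weakly compact on $E_C$, so $a_E=a_{E'}$ by B1. For the common value $a$, the operator $T-Ga$ is negligible on every separable subspace, hence negligible. Uniqueness and the estimate follow from Lemma~\ref{lem-norm}.
\end{proof}

The next lemma is an $\ell_1$-version of \cite[Lemma 3.13]{P}.

\begin{lemma}\label{lem-limit}
Suppose that $a_C\in\ell_1(C,Y)$ is given for every countable subgraph $C\subseteq X$, that the norms $\|a_C\|$ are bounded, and that $a_{C'}|C=a_C$ whenever $C\subseteq C'$. Then there is an $a\in\ell_1(X,Y)$ with $a|C=a_C$ for all $C$.
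\end{lemma}

\begin{proof}
The norm $\|a_C\|$ is non-decreasing in $C$. The countable subgraphs form a countably directed set, so the supremum is attained at some $C_0$. For $C_0\subseteq C\subseteq C'$ and $\sigma:C\to Y$ we therefore have
$$|a_C(\sigma)|=\sum_{\va|C=\sigma}|a_{C'}(\va)|.$$
It follows that $\sum_\sigma|a_C(\sigma)|^2$ is non-increasing above $C_0$. Its infimum is attained at some $C_1\supseteq C_0$. For $C_1\subseteq C\subseteq C'$, each of the displayed sums then has at most one non-zero term. Thus restriction is a bijection from the support of $a_{C'}$ to the support of $a_C$, and it preserves coefficients. Each $\sigma$ in the support of $a_{C_1}$ so determines a compatible family of extensions, that is, a morphism $\bar\sigma:X\to Y$. Put $a=\sum_\sigma a_{C_1}(\sigma)\bar\sigma$.
\end{proof}

\begin{mtheorem}\label{main}
Let $G$ satisfy Axioms A1, A2, B1 and B2. Every operator $T:GX\to GY$ has a unique representation
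$$T=Ga+W$$
with $a\in\ell_1(X,Y)$ and $W$ strictly singular. The maps (\ref{eq-main}) are isometric isomorphisms. An operator $GX\to GY$ is strictly singular if and only if it is weakly compact.
\end{mtheorem}

\begin{proof}
For each countable $C\subseteq X$ apply Lemma~\ref{lem-countable} to the restriction of $T$ to $GC$. The resulting elements $a_C$ have norm at most $\|T\|$, and they are compatible by uniqueness. Let $a$ be given by Lemma~\ref{lem-limit}. The operator $W=T-Ga$ is negligible on each $GC$, hence negligible by A1. In particular it is strictly singular.

Lemma~\ref{lem-norm} gives uniqueness and shows that (\ref{eq-main}) is isometric. If $T$ is strictly singular or weakly compact, then so is $Ga=T-W$. In that case $a=0$, and $T=W$ has both properties.
\end{proof}

\section{A functor which satisfies the axioms}\label{sec-construction}

Fix a Banach space $Z$, possibly zero, with no copy of $\ell_\infty$. Put
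$$\mu=2^{|Z|+\aleph_0},\qquad \lambda=\mu^{++}.$$
Then $\lambda$ is regular, $\lambda^{\aleph_0}=\lambda$, and $\nu^{\aleph_0}<\lambda$ for all $\nu<\lambda$. By the $\Delta$-system lemma \cite[II.1.6]{Ku}, every family of $\lambda$ countable sets has a subfamily of size $\lambda$ whose pairwise intersections are all equal.

\subsection{Application of a colouring theorem}

Rinot \cite{Ri} proved the principle $\mathrm{Pr}_1(\lambda,\lambda,\lambda,\kappa)$ for all regular $\kappa,\lambda$ such that $\kappa^+<\lambda$ and $\lambda$ has a non-reflecting stationary set of ordinals of cofinality at least $\kappa$. We take $\kappa=\aleph_1$. The ordinals of cofinality $\mu^+$ form such a set, and we obtain the following.

\begin{theorem}\label{rinot}
There is a map $r:[\lambda]^2\to\lambda$ with this property. For every $\gamma<\lambda$, every family of $\lambda$ pairwise disjoint non-empty countable subsets of $\lambda$ has two members $A\ne A'$ such that $r$ is constantly $\gamma$ on $A\times A'$.
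\end{theorem}

\begin{lemma}\label{lem-colour}
There is a partial map $\col$ from $[\lambda]^2$ to $\cc$ with this property. Let $\tau<\cc$, let $A_i$ $(i<\lambda)$ be pairwise disjoint countable subsets of $\lambda$, and let $\alpha_i\in A_i$. Then there is an infinite $I\subseteq\lambda$ such that, for distinct $i,j\in I$, we have $\col(\alpha_i,\alpha_j)=\tau$ and $\col$ is undefined on all other pairs from $A_i\times A_j$.
\end{lemma}

\begin{proof}
Choose distinct functions $s_\alpha:\mu^+\to2$ for $\alpha<\lambda$. List as $(\sigma_\gamma,\tau_\gamma)$, $\gamma<\mu^+$, all pairs consisting of a countable partial function from $\mu^+$ to $2$ and an ordinal below $\cc$. If $\gamma=r(\alpha,\beta)<\mu^+$ and both $s_\alpha$ and $s_\beta$ extend $\sigma_\gamma$, put $\col(\alpha,\beta)=\tau_\gamma$. Otherwise leave it undefined.

For each $i$ there is a $\gamma$ such that $\tau_\gamma=\tau$ and $\alpha_i$ is the only $\alpha\in A_i$ with $\sigma_\gamma\subseteq s_\alpha$. After passing to $\lambda$ of the indices we may use one $\gamma$ for all $i$. Call $\{i,j\}$ good if $r$ is constantly $\gamma$ on $A_i\times A_j$. By Theorem~\ref{rinot}, every set of $\lambda$ indices contains a good pair. The Erd\H{o}s--Dushnik--Miller theorem $\lambda\to(\lambda,\omega)^2$ \cite[Chapter 9]{J} yields an infinite set $I$ all of whose pairs are good. This set is as required.
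\end{proof}

\subsection{The cells}

Let $\Gamma$ be a set of representatives of the countable graphs, and let $U$ be the closed unit ball of $\ell_\infty$. By recursion on $\xi<\omega_1$ we define the \emph{cells} of stage $\xi$. Each cell $d$ has a graph $C_d\in\Gamma$ and a set $\Lambda_d\subseteq\lambda$ of size $\lambda$, and the sets $\Lambda_d$ are pairwise disjoint.

For a graph $X$ and $\xi\le\omega_1$, let $V_\xi(X)$ be the following set of \emph{generators}:
\begin{itemize}
\item the elements of $Z$, regarded as formal symbols;
\item the symbols $\va e(\alpha,f)$, where $\alpha\in\Lambda_d$ for a cell $d$ of stage less than $\xi$, $\va\in\Hom(C_d,X)$ and $f\in U$.
\end{itemize}
Put $V(X)=V_{\omega_1}(X)$. We omit $\va$ when it is the identity of $C_d$. A morphism $h:X\to Y$ acts on generators by fixing $Z$ and sending $\va e(\alpha,f)$ to $(h\va)e(\alpha,f)$. This action, and all scalar functions on generators, are extended linearly to finite formal combinations.

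We call the pair $(\va,d)$ a \emph{copy} of $d$, and the pair $(\va,\alpha)$ a \emph{block} of this copy. The block \emph{meets} a set $S$ if $\va e(\alpha,f)\in S$ for some $f$. A generator $\va e(\alpha,f)$ has the stage of its cell.

The next two definitions form one recursion. Admissibility on $V_\xi(X)$ refers only to cells of stage less than $\xi$.

\begin{definition}\label{def-cell}
A cell of stage $\xi$ is a triple $d=(\xi,C,D)$, where $C=C_d\in\Gamma$ and $D$ is a countable subset of $V_\xi(C)$. We attach the following data to it.
\begin{itemize}
\item[(a)] A linear map $\iota_d$ from the formal span of $D$ to $\ell_\infty$ such that
$$\|\iota_dy\|=\sup\{|x(y)|: x\text{ is admissible on }V_\xi(C)\}.$$
It exists because separable normed spaces embed isometrically into $\ell_\infty$.
\item[(b)] The \emph{types} of $d$. These are the pairs $p=(c,y)$, where $c$ is a non-zero finitely supported rational function on $U$, $y$ is a rational combination of elements of $D$, and
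$$\sum_f|c(f)|\le\tfrac14,\qquad \sum_fc(f)f=\iota_dy.$$
There are $\cc$ types, listed without repetition as $p_{d,\tau}$ $(\tau<\cc)$.
\item[(c)] The \emph{defects}
$$u(\alpha,p)=\sum_fc(f)e(\alpha,f)-y\qquad(\alpha\in\Lambda_d,\ p=(c,y)).$$
\end{itemize}
The type $p_{d,\tau}$ \emph{joins} $\alpha,\beta\in\Lambda_d$ if $\col(\alpha,\beta)=\tau$. We then say also that it joins the blocks $(\va,\alpha)$ and $(\va,\beta)$. At most one type joins a given pair. A \emph{$p$-clique} is a finite subset of $\Lambda_d$ any two of whose elements are joined by $p$.
\end{definition}

\begin{definition}\label{def-admissible}
A set $S\subseteq V(X)$ is \emph{closed} if, whenever $p$ joins two blocks $(\va,\alpha)$ and $(\va,\beta)$ which both meet $S$, the set $S$ contains the images under $\va$ of all generators occurring in $u(\alpha,p)$.

A function $x:S\to\K$ on a closed set $S\supseteq Z$ is \emph{admissible} if:
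\begin{itemize}
\item[(i)] its restriction to $Z$ is a linear functional of norm at most $1$;
\item[(ii)] $|x(v)|\le1$ for all $v\in S\setminus Z$;
\item[(iii)] $\sum_{\alpha\in F}|x(\va u(\alpha,p))|\le1$ whenever $F$ is a $p$-clique with at least two elements and all blocks $(\va,\alpha)$, $\alpha\in F$, meet $S$.
\end{itemize}
\end{definition}

By induction each stage has at most $\lambda$ cells. So the sets $\Lambda_d$ can be chosen, if we first reserve a separate part of $\lambda$ of size $\lambda$ for each stage.

The sets $V_\xi(X)$ are closed. Every finite set of generators lies in a finite closed set. To see this, consider the highest stage which occurs, and add the generators demanded by the finitely many joined pairs of blocks of that stage. This creates no new blocks of that stage. Then pass to the highest lower stage which now occurs, and repeat. The process ends because the stages decrease.

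Let $d=(\xi,C,D)$, let $\va:C\to X$, and let $x$ be admissible on $V_\xi(X)$. Then $x\circ\va$ is admissible on $V_\xi(C)$. By the Hahn--Banach theorem there is a $\psi\in\ell_\infty^*$ with
$$\|\psi\|\le1,\qquad \psi(\iota_dy)=x(\va y)\ \text{ for all $y$ in the span of $D$}.$$
We call such a $\psi$ a \emph{default} for the copy $(\va,d)$. However $x$ is extended to the generators of this copy, we have, for $p=(c,y)$,
\begin{equation}\label{eq-defect}
x(\va u(\alpha,p))=\sum_fc(f)\big(x(\va e(\alpha,f))-\psi(f)\big).
\end{equation}
Hence a defect has value $0$ if all generators of its block take the default values $\psi(f)$. If (ii) holds, its value has modulus at most $\frac12$ in any case. In particular, the inequality in (iii) is automatic for one-element cliques.

\begin{lemma}\label{lem-extension}
Every admissible function on a closed set $S\supseteq Z$ extends to an admissible function on $V(X)$. One such extension gives all generators outside $S$ their default values.
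\end{lemma}

\begin{proof}
Suppose the extension $x$ is defined and admissible on $V_\xi(X)$. Choose a default $\psi$ for each copy of stage $\xi$, and put $x(\va e(\alpha,f))=\psi(f)$ for the generators outside $S$. In a sum as in (iii), blocks not meeting $S$ contribute $0$. If only one block meets $S$, the sum is at most $\frac12$. If at least two do, their defects involve only generators from $S$, and the sum is at most $1$ by assumption. At limit stages take unions.
\end{proof}

\begin{definition}\label{def-G}
On the formal span of $V(X)$ consider the seminorm
$$\|q\|=\sup\{|x(q)|:x\text{ is admissible on }V(X)\}.$$
Let $GX$ be the completion of the associated normed space. The action of a morphism $h:X\to Y$ on generators induces a contraction $Gh:GX\to GY$.
\end{definition}

Conditions (i)--(iii) say that $|x(q)|\le1$ for $q$ in a certain set of formal combinations, and these combinations have norm at most $1$. So the admissible functions on $V(X)$ are exactly the functionals of norm at most $1$ on $GX$. By Lemma~\ref{lem-extension}, $Z$ is isometrically embedded in $GX$, and each $\iota_d$ is isometric for the norm of $GC_d$.

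\begin{lemma}\label{lem-free}
Let $d=(\xi,C,D)$, let $\alpha\in\Lambda_d$, and let $Y$ be a graph. Every assignment of scalars of modulus at most $1$ to the generators $\va e(\alpha,f)$, where $\va:C\to Y$ and $f\in U$, extends to an admissible function on $V(Y)$ which vanishes on $V_\xi(Y)$.
\end{lemma}

\begin{proof}
Together with $V_\xi(Y)$, these generators form a set which meets only one block in each copy of $d$. This set is therefore closed, and the prescribed function on it is admissible. Apply Lemma~\ref{lem-extension}.
\end{proof}

\begin{proposition}\label{prop-easy}
The functor $G$ satisfies A1 and B1. The density of $GX$ is $\max(\lambda,|X|^{\aleph_0})$.
\end{proposition}

\begin{proof}
For a subgraph $C\subseteq X$, the set $V(C)$ is a closed subset of $V(X)$, and the two notions of admissibility on it agree. Lemma~\ref{lem-extension} shows that $GC\to GX$ is isometric. Each generator comes from a countable subgraph, which gives the rest of A1.

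For B1 we may assume $C\in\Gamma$. Fix a cell $d$ with $C_d=C$, an $\alpha\in\Lambda_d$, and distinct $f_0,f_1,\ldots\in U$. By Lemma~\ref{lem-free}, the vectors $\va e(\alpha,f_n)$, indexed by $\va$ and $n$, are isometrically equivalent to the unit vector basis of an $\ell_1$-space. Let $E_C$ be the closed span of the vectors $e(\alpha,f_n)$.

The number of generators outside $Z$ is $\max(\lambda,|X|^{\aleph_0})$, as one sees from the cells of the empty graph and of the infinite edgeless graph. Any two of them are at distance at least $1$. Indeed, if $v$ has stage $\xi$, the function on $V_{\xi+1}(X)$ which is $1$ at $v$ and $0$ elsewhere is admissible.
\end{proof}

In the remaining arguments, a \emph{model} is a countable elementary submodel of $H(\theta)$, for a large regular $\theta$. We require that it have as elements $Z$, $\col$,, the system of all cells with their data, and the graph $Y$ under discussion. A model $M$ includes each of its countable elements as a subset. It contains $\va e(\alpha,f)$ if and only if it contains $\va$, $\alpha$ and $f$. With $\alpha$ it contains the cell of $\alpha$, and with two joined ordinals it contains the type which joins them. Consequently
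$$S_M=Z\cup(V(Y)\cap M)$$
is closed.

\subsection{No copy of $\ell_\infty$ exists}

\begin{lemma}\label{lem-copy}
Let $S_0\subseteq V(Y)$ be countable, and let $q_i$ $(i<\omega_1)$ be rational combinations of generators. There is an uncountable $I\subseteq\omega_1$ with the following property. For every functional $x$ on $GY$ with $\|x\|\le\frac12$ and $x|Z=0$ there is a functional $x'$ such that
$$\|x'\|\le1,\qquad x'|Z=0,\qquad x'|S_0=x|S_0,$$
and $x'(q_i)$ is the same for all $i\in I$.
\end{lemma}

\begin{proof}
\emph{The choice of $I$.} Let $K_i$ be a finite closed set containing the generators of $q_i$. The \emph{parts} of a generator $\va e(\alpha,f)$ are the generator itself, its copy, its block and the vector $f$. The only part of an element of $Z$ is that element. Let $K_i^+$ be the set of all parts of elements of $K_i$.

We may assume that the finite sets $K_i^+$ form a $\Delta$-system with root $R$. Take a model $M$ containing $R$ and $S_0$. After discarding countably many indices we have $K_i^+\cap M=R$ for all $i$. The sets $K_i^+\setminus M$ are pairwise disjoint.

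Call $\va u(\alpha,p)$ \emph{critical for $i$} if the block $(\va,\alpha)$ lies in $K_i^+\setminus M$ and is joined by $p$ to another block in $K_i^+$. There are finitely many such defects. Since $K_i$ is closed, each of them is a rational combination of elements of $K_i$.

Enumerate $K_i$ as $v_{i1},\ldots,v_{im}$. The following data admit only countably many possibilities, so they are constant on an uncountable set $I$:
\begin{itemize}
\item the number $m$, and the set of those $j$ for which $v_{ij}\in Z$;
\item for each $j$, which parts of $v_{ij}$ lie in $R$, and what those parts are;
\item the vector of coefficients of $q_i$;
\item the set of vectors of coefficients of the defects critical for $i$.
\end{itemize}
Fix an index $o\in I$.

\emph{The definition of $x'$.} Extend $x|S_M$ by default values to an admissible $x^0$ on $V(Y)$, and let $\psi_{\va,d}$ be the defaults used. Then $x^0$ vanishes on every defect whose block is outside $M$. Put
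$$x'|S_M=x|S_M,\qquad x'(v_{ij})=x^0(v_{oj})\quad(i\in I,\ j\le m).$$
These rules are consistent. If $v_{ij}\in M$, then $v_{ij}=v_{oj}$. If $v_{ij}\in Z$, then both rules give $0$. Any other $v_{ij}$ belongs to only one of the sets $K_i$. By the choice of $I$,
\begin{equation}\label{eq-critical}
x'(q_i)=x^0(q_o)\quad\text{and}\quad x'\text{ vanishes on all defects critical for }i\qquad(i\in I).
\end{equation}

We give the remaining generators default values, stage by stage, and check admissibility as we go. For a copy $(\va,d)\in M$ with $d=(\xi,C,D)$ we have $\va D\subseteq M$. So $x'$ and $x^0$ agree on $\va D$, and we use $\psi_{\va,d}$ again as the default for this copy.

\emph{Admissibility.} Only (iii) needs proof. Consider a copy $(\va,d)$, a type $p=(c,y)$ and a $p$-clique $F$, and assume that $x'$ is admissible on the lower stages. Put
$$F_*=\{\alpha\in F:(\va,\alpha)\in M\},\qquad F_i=\{\alpha\in F:(\va,\alpha)\in K_i^+\setminus M\}\quad(i\in I).$$
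The other elements of $F$ contribute $0$ to the sum in (iii), because their blocks have only default values. By (\ref{eq-critical}), each $F_i$ with at least two elements also contributes $0$.

Suppose that $(\va,d)\notin M$. Then $F_*$ is empty and at most one $F_i$ is non-empty. So the sum is at most $\frac12$.

Suppose that $(\va,d)\in M$, and write $\psi=\psi_{\va,d}$. If $F_*$ has at least two elements, then $p\in M$, and $x'$ agrees with $x$ on the corresponding defects. As $\|x\|\le\frac12$, the contribution of $F_*$ is at most $\frac12$. The same bound holds if $F_*$ has one element.

Now let $F_i=\{\alpha\}$. We claim that $x'(\va e(\alpha,f))=\psi(f)$ unless $f\in K_i^+\setminus M$. This is clear if the generator is not in $K_i$. If it is $v_{ij}$ and $f\in M$, then $v_{oj}$ has the same copy and the same vector $f$, and its block is outside $M$. So $x'(v_{ij})=x^0(v_{oj})=\psi(f)$, as claimed. By (\ref{eq-defect}),
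$$|x'(\va u(\alpha,p))|\le2\sum_{f\in K_i^+\setminus M}|c(f)|.$$
The sets $K_i^+\setminus M$ are disjoint, so all the $F_i$ together contribute at most $2\sum_f|c(f)|\le\frac12$. The total is at most $1$.
\end{proof}

Fix infinite sets $b_i\subseteq\omega$ $(i<\omega_1)$ with pairwise finite intersections. We write $\one_b$ for the characteristic function of $b$, and $\delta_n$ for the unit vectors of $\ell_\infty$.

\begin{lemma}\label{lem-quotient}
The quotient $GY/Z$ contains no copy of $\ell_\infty$.
\end{lemma}

\begin{proof}
Suppose that $J:\ell_\infty\to GY/Z$ is an isomorphic embedding. We identify functionals on the quotient with functionals on $GY$ which vanish on $Z$. By the Hahn--Banach theorem there are $\varepsilon>0$ and functionals $x_k$ $(k<\omega)$ on the quotient such that
$$\|x_k\|\le\tfrac12,\qquad x_k(Jf)=\varepsilon f(k)\quad(f\in\ell_\infty).$$
Choose a countable $S_0\subseteq V(Y)$ whose closed span in the quotient contains every $J\delta_n$. Choose rational combinations $q_i$ whose images are at distance less than $\varepsilon/2$ from $J\one_{b_i}$. Lemma~\ref{lem-copy} gives a single uncountable set $I$ and functionals $x_k'$ for all $k$.

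The functional $\rho_k(f)=x_k'(Jf)-\varepsilon f(k)$ vanishes on $c_0$. The sets $b_i$ are almost disjoint, so $\sum_i|\rho_k(\one_{b_i})|\le\|\rho_k\|$. Hence there are distinct $i,j\in I$ with $\rho_k(\one_{b_i})=\rho_k(\one_{b_j})=0$ for all $k$. For $k\in b_i\setminus b_j$ we obtain
$$\varepsilon=|x_k'(J\one_{b_i})-x_k'(J\one_{b_j})|<|x_k'(q_i)-x_k'(q_j)|+\varepsilon=\varepsilon,$$
a contradiction.
\end{proof}

\begin{proposition}\label{prop-A2}
The functor $G$ satisfies A2.
\end{proposition}

\begin{proof}
Not containing $\ell_\infty$ is a three-space property \cite{CaG}. We include the argument. Let $J:\ell_\infty\to GY$ be an isomorphic embedding and let $Q:GY\to GY/Z$ be the quotient map. By Lemma~\ref{lem-quotient} and Theorem~\ref{rosenthal}, $QJ$ is completely continuous. So it sends bounded disjointly supported sequences to norm null sequences.

After restricting to an infinite set of coordinates, we can choose $w_n\in GY$ with $Qw_n=QJ\delta_n$ and with $\sum\|w_n\|$ so small that
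$$J'f=Jf-\sum_nf(n)w_n$$
is still an embedding. Then $QJ'$ is completely continuous and vanishes on $c_0$.

Suppose that $QJ'$ is non-zero on every $\ell_\infty(b_i)$. Then there are $\varepsilon>0$ and vectors $f_0,f_1,\ldots\in U$, supported on distinct sets $b_i$, with $\|QJ'f_n\|>\varepsilon$. Changing finitely many coordinates of each $f_n$ makes their supports disjoint, which is a contradiction. So $J'$ embeds some $\ell_\infty(b_i)$ into $Z$, contrary to the assumption on $Z$.
\end{proof}

\subsection{Operators}

\begin{lemma}\label{lem-generic}
Let $d=(\xi,C,D)$ be a cell, let $p$ be a type of $d$, and let $T:GC\to GY$ be an operator. For all $\alpha\in\Lambda_d$, with fewer than $\lambda$ exceptions, $Tu(\alpha,p)$ belongs to the closed span of $\{\va u(\alpha,p):\va\in\Hom(C,Y)\}$.
\end{lemma}

\begin{proof}
Suppose not. By the Hahn--Banach theorem there are $\varepsilon>0$, distinct $\alpha_i\in\Lambda_d$ $(i<\lambda)$ and admissible functions $x_i$ on $V(Y)$ such that
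\begin{equation}\label{eq-xi}
x_i(Tu(\alpha_i,p))>\varepsilon,\qquad x_i(\va u(\alpha_i,p))=0\ \text{ for all }\va:C\to Y.
\end{equation}
Choose models $M_i$ containing $T$, $p$ and $\alpha_i$. Then $Tu(\alpha_i,p)$ lies in the closed span of $S_{M_i}$.

After thinning out, we may assume that the $M_i$ form a $\Delta$-system with root $M$ and that no $\alpha_i$ lies in $M$. There are at most $\mu$ scalar functions on $Z\cup(V(Y)\cap M)$, so we may also assume that all $x_i$ agree on this set. Write $p=p_{d,\tau}$. Apply Lemma~\ref{lem-colour} to $\tau$, the sets $A_i=\lambda\cap(M_i\setminus M)$ and the elements $\alpha_i$. This gives an infinite set $I$. Put
$$S=\bigcup_{i\in I}S_{M_i},\qquad x=\bigcup_{i\in I}x_i|S_{M_i}.$$

We claim that $S$ is closed and $x$ is admissible on it. Let $(\va,d')$ be a copy, and let $F$ be a $p'$-clique of $d'$ with at least two elements, all of whose blocks $(\va,\alpha)$ meet $S$. We must show that $S$ contains the images under $\va$ of the generators of $u(\alpha,p')$ for $\alpha\in F$, and that (iii) holds. Each of these blocks lies in some $M_i$ with $i\in I$. If a single $M_i$ contains them all, both assertions follow from the corresponding ones for $S_{M_i}$ and $x_i$.

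Otherwise $\va$ lies in two different models, so $\va\in M$. Moreover $F\setminus M$ meets at least two of the sets $A_i$ with $i\in I$. Each $\alpha\in F\cap A_i$ is therefore joined to an element of some $A_j$ with $j\in I$ and $j\ne i$. The choice of $I$ forces $\alpha=\alpha_i$, $d'=d$ and $p'=p$.

Since $p$ lies in all the models, the required generators belong to $S$. By (\ref{eq-xi}), the elements of $F\setminus M$ contribute $0$ to the sum in (iii). On the defects indexed by $F\cap M$, the function $x$ agrees with the admissible function $x_i$, for any $i\in I$. So the sum is at most $1$, and the claim is proved.

By Lemma~\ref{lem-extension}, $x$ extends to a functional of norm at most $1$ on $GY$. It agrees with $x_i$ on $Tu(\alpha_i,p)$ for each $i\in I$. For any finite $I_0\subseteq I$, the set $\{\alpha_i:i\in I_0\}$ is a $p$-clique, so $\|\sum_{i\in I_0}u(\alpha_i,p)\|\le1$. Therefore
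$$\varepsilon|I_0|\le\sum_{i\in I_0}x(Tu(\alpha_i,p))\le\|T\|.$$
This is impossible when $I_0$ is large.
\end{proof}

\begin{proposition}\label{prop-B2}
The functor $G$ satisfies B2.
\end{proposition}

\begin{proof}
We may assume that $C\in\Gamma$. The separable space $E$ lies in the closed span of a countable set $D\subseteq V(C)$. There is a $\xi<\omega_1$ with $D\subseteq V_\xi(C)$, so $d=(\xi,C,D)$ is a cell. It has $\cc$ types, and $\lambda>\cc$ is regular. Hence some $\alpha\in\Lambda_d$ satisfies the conclusion of Lemma~\ref{lem-generic} for all types at once. Fix such an $\alpha$.

Let $p=(c,y)$ be a type. By Lemma~\ref{lem-free}, for finitely supported $a$ we have
$$\Big\|\sum_\va a(\va)\,\va u(\alpha,p)\Big\|\ge\|a\|\sum_f|c(f)|.$$
So the vectors $\va u(\alpha,p)$ are equivalent to the unit vector basis of $\ell_1(C,Y)$. It follows that
$$Tu(\alpha,p)=(Ga_p)u(\alpha,p)$$
for a unique $a_p\in\ell_1(C,Y)$.

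We show that $a_p$ does not depend on $p$. Let $p=(c,y)$ and $p'=(c',y')$ be types with $c$ and $c'$ linearly independent. Then $p''=\frac12(p+p')$ is a type, and $2u(\alpha,p'')=u(\alpha,p)+u(\alpha,p')$. Apply $T$, and use Lemma~\ref{lem-free} to compare the coefficients of $\va e(\alpha,f)$. We get
$$a_p(\va)\,c+a_{p'}(\va)\,c'=a_{p''}(\va)\,(c+c')\qquad\text{for all }\va.$$
Hence $a_p=a_{p'}$. If $c$ and $c'$ are dependent, compare both types with a third one whose first component is independent of them. Let $a$ be the common value, and put $W=T-Ga$.

The operator $W$ annihilates all the defects $u(\alpha,p)$. After rescaling, this says that
\begin{equation}\label{eq-linear}
\sum_fc(f)f=\iota_dy\quad\Longrightarrow\quad\sum_fc(f)\,We(\alpha,f)=Wy
\end{equation}
for every finitely supported rational $c$ and every rational combination $y$ of elements of $D$. (For $c=0$ this holds because $\iota_d$ is isometric.)

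Taking $y=0$, we see that the map $f\mapsto We(\alpha,f)$ on $U$ respects all rational linear relations. It therefore extends to a rationally linear map $\Theta:\ell_\infty\to GY$. This map is bounded by $\|W\|$ on $U$, so it is continuous and $\K$-linear. By (\ref{eq-linear}), $\Theta\iota_dy=Wy$ for all rational combinations $y$ of elements of $D$. By continuity, $W$ factors through $\ell_\infty$ on the closed span of $D$, and hence on $E$.
\end{proof}

Propositions~\ref{prop-easy}, \ref{prop-A2} and \ref{prop-B2} verify all the axioms, so Main Theorem~\ref{main} applies.

\begin{theorem}\label{thm-embedding}
Let $Z$ be a real or complex Banach space with no copy of $\ell_\infty$, and let $\lambda=(2^{|Z|+\aleph_0})^{++}$. There is a functor $G$ from graphs to Banach spaces and linear contractions such that, for all graphs $X$ and $Y$:
\begin{itemize}
\item[(a)] $GX$ contains $Z$ isometrically and has density $\max(\lambda,|X|^{\aleph_0})$;
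\item[(b)] the natural map $\ell_1(\Hom(X,Y))\to\LL(GX,GY)/\Sing(GX,GY)$ is an isometric isomorphism;
\item[(c)] an operator $GX\to GY$ is strictly singular if and only if it is weakly compact.
\end{itemize}
\end{theorem}

\section{Applications to particular classes of Banach spaces}\label{sec-applications}

\subsection{Indecomposable spaces}

\begin{corollary}\label{cor-embed}
For a Banach space $Z$ the following conditions are equivalent.
\begin{itemize}
\item[(a)] $Z$ contains no copy of $\ell_\infty$.
\item[(b)] $Z$ embeds isometrically into a Banach space on which every operator is a scalar multiple of the identity plus a strictly singular operator.
\item[(c)] $Z$ embeds isomorphically into an indecomposable Banach space.
\end{itemize}
\end{corollary}

\begin{proof}
To obtain (b) from (a), apply Theorem~\ref{thm-embedding} to a graph with one vertex.

Let $P$ be a projection on an infinite-dimensional space as in (b). Its class modulo strictly singular operators is an idempotent scalar. So $P$ or $1-P$ is a strictly singular projection, and therefore has finite rank. This gives (c).

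Finally, a copy of $\ell_\infty$ is complemented in every Banach space which contains it, and $\ell_\infty\cong\ell_\infty\oplus\ell_\infty$. So (c) implies (a).
\end{proof}

For example, all reflexive spaces and all spaces $c_0(I)$ and $\ell_1(I)$, of any density, are subspaces of indecomposable spaces.

For every infinite cardinal $\kappa$ there is a rigid system of $2^\kappa$ graphs of cardinality $\kappa$. This means that the only morphisms between its members are the identities; see \cite{PT} and \cite[Section 5]{P}. Theorem~\ref{thm-embedding} with $Z=0$ gives the following.

\begin{corollary}
Let $\kappa=\kappa^{\aleph_0}\ge\cc^{++}$. There are $2^\kappa$ indecomposable Banach spaces of density $\kappa$ such that every operator on one of them is a scalar plus a strictly singular operator, and every operator between two different ones is strictly singular.
\end{corollary}

\subsection{Prescribed algebras of operators}

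Every monoid is the endomorphism monoid of a graph \cite{PT}. The maps (\ref{eq-main}) respect composition, so we obtain a realization theorem.

\begin{corollary}
Let $N$ be a monoid and let $Z$ be a Banach space with no copy of $\ell_\infty$. There is a Banach space $E$ containing $Z$ isometrically such that $\LL(E)/\Sing(E)$ is isometrically isomorphic to the convolution algebra $\ell_1(N)$. The quotient map $\LL(E)\to\ell_1(N)$ is split by a contractive homomorphism of algebras.
\end{corollary}

\subsection{Proper classes of Banach spaces}

Vop\v{e}nka's principle states that every proper class of structures of one language has two distinct members with an elementary embedding between them. Equivalently, there is no proper class of graphs without morphisms between distinct members \cite[Chapter 6]{AR}.

\begin{corollary}
Vop\v{e}nka's principle fails if and only if there is a proper class of infinite-dimensional Banach spaces such that all operators between distinct members are strictly singular.
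\end{corollary}

\begin{proof}
If the principle fails, apply $G$ to a proper class of graphs without morphisms between distinct members. Conversely, regard Banach spaces as structures with the vector space operations and the predicates $\|x\|\le t$ for real $t$. An elementary embedding is then a linear isometry, and it is not strictly singular when its domain is infinite-dimensional.
\end{proof}

\end{document}
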